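\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}

\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\Hg}{\mathcal{H}_{\operatorname{glob}}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{conjecture}{Conjecture}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\title[Hilbert transform with general measures in $L^p$]{The two-weight $L^p$ inequality for\\ the Hilbert transform with general measures}
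\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $1<p<\infty$, we characterize the pairs of Radon measures $\sigma,w$ on $\R$ for which the Hilbert transform is bounded from $L^p(\sigma)$ to $L^p(w)$. The conditions are scalar: testing on intervals, tailed $A_p$ conditions with holes and, if $p\neq2$, one packing condition. This proves the conjectures of Hyt\"onen and Vuorinen in a stronger form. We also characterize the weak-type inequality. The proof, which is new even for $p=2$, rests on Cotlar's three-point identity and a rising sun decomposition of extremal functions.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\sigma$ and $w$ be positive Radon measures on $\R$, and let $1<p<\infty$. The two-weight problem for the Hilbert transform
\[
  H(f\ud\sigma)(x)=\int\frac{f(y)}{x-y}\ud\sigma(y)
\]
asks for a real-variable description of the pairs for which
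\begin{equation}\label{eq:norm}
  \|H(f\ud\sigma)\|_{L^p(w)}\le\cN\|f\|_{L^p(\sigma)}\qquad\forall f\in L^p(\sigma).
\end{equation}
For $p=2$, Nazarov, Treil and Volberg \cite{Vol} conjectured that interval testing and a Poisson $A_2$ condition suffice. This was proved by Lacey, Sawyer, Shen and Uriarte-Tuero \cite{LSSU,Lac} for measures without common point masses, and by Hyt\"onen \cite{Hyt} in general, with an $A_2$ condition that has holes. The literal analogue is false for every $p\neq2$, by an example of Alexis, Luna-Garcia, Sawyer and Uriarte-Tuero \cite{ALSU}.

Following Vuorinen's work on dyadic shifts \cite{Vuo}, Hyt\"onen and Vuorinen \cite{HV} conjectured characterizations by $\ell^2$-valued, or `quadratic', conditions. Sawyer and Wick confirmed this for doubling measures \cite{SW1}. They also did so for $\frac43<p<4$, assuming no common point masses and an additional `extended energy' condition \cite{SW2}. To our knowledge, these are the strongest results so far.

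We solve the problem for all exponents and all measures. For a bounded interval $I$, possibly a single point, put
\[
  \kappa_I(x):=\frac{1_{I^c}(x)}{|I|+\dist(x,I)}.
\]
A star on a constant means that $(\sigma,w,p)$ is replaced by $(w,\sigma,p')$. Implicit constants depend only on $p$. The meaning of $H$ is specified in Section~\ref{ss:interp}.

\begin{theorem}\label{thm:main}
Let $1<p<\infty$, and let $\sigma,w$ be Radon measures on $\R$. Let $\Hg$, $\cH$ and $\cA$ be the best constants, over all bounded intervals $I$, in the global and local testing conditions
\begin{equation}\label{eq:test}
  \|H(1_I\ud\sigma)\|_{L^p(w)}\le\Hg\,\sigma(I)^{1/p},\qquad
  \|1_IH(1_I\ud\sigma)\|_{L^p(w)}\le\cH\,\sigma(I)^{1/p},
\end{equation}
and in the Muckenhoupt condition
\begin{equation}\label{eq:Ap}
  \sigma(I)^{1/p'}\|\kappa_I\|_{L^p(w)}\le\cA.
\end{equation}
If $p\le2$, let $\cP:=0$. If $p>2$, let $\cP$ be the best constant in the packing condition
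\begin{equation}\label{eq:pack}
  \sum_{J}\sigma(J)\Big(\sigma(J)\int_I\kappa_J^2\ud w\Big)^{\frac p{p-2}}\le\cP^{\frac{2p}{p-2}}\,w(I),
\end{equation}
over all $I$ and all finite families of pairwise disjoint intervals $J\subseteq I$. Then the best constant in \eqref{eq:norm}, finite or not, satisfies
\[
  \cN\eqsim\Hg+\Hg^*+\cP+\cP^*\eqsim\cH+\cH^*+\cA+\cA^*+\cP+\cP^*.
\]
\end{theorem}

At most one of $\cP,\cP^*$ is nonzero. For $p=2$ both vanish, and we recover the main theorem of \cite{Hyt}. For $p\ne2$ the packing condition cannot be dropped, by \cite{ALSU}. The quantity in parentheses in \eqref{eq:pack} is, up to constants, the $A_2$ characteristic with a hole from \cite{Hyt}, computed for $1_Iw$. By the duality of $\ell^{p/2}$ and $\ell^{p/(p-2)}$, condition \eqref{eq:pack} is equivalent to
\begin{equation}\label{eq:packDual}
  \int_I\sum_J\big(a_J\sigma(J)\kappa_J\big)^2\ud w\le\cP^2\,w(I)^{1-2/p}\Big(\sum_Ja_J^p\sigma(J)\Big)^{2/p}\qquad\forall a_J\ge0.
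\end{equation}

The proof passes through the weak-type inequality $L^p(\sigma)\to L^{p,\infty}(w)$, which we write in the equivalent form
\begin{equation}\label{eq:weak}
  \int_E|H(f\ud\sigma)|\ud w\le\cW\,\|f\|_{L^p(\sigma)}\,w(E)^{1/p'}\qquad\text{for all Borel sets }E.
\end{equation}
For this inequality, one of the two testing conditions is enough.

\begin{theorem}\label{thm:weak}
The best constant in \eqref{eq:weak} satisfies
\[
  \cW\eqsim\Hg^*+\cP\quad\text{if }p\neq2,\qquad
  \Hg^*\le\cW\lesssim\Hg^*+\cA\quad\text{if }p=2.
\]
Moreover, $\cN\eqsim\cW+\cW^*$ for all $1<p<\infty$.
\end{theorem}

An exact characterization of $\cW$ for $p=2$ is given in Remark~\ref{rem:two}.

To state the conjectures of \cite{HV}, which we take in the formulation of \cite{SW2}, let $\cQ$ and $\cA_{\ell^2}$ be the best constants in
\begin{align*}
  \Big\|\Big(\sum_i|a_iH(1_{I_i}\ud\sigma)|^2\Big)^{1/2}\Big\|_{L^p(w)}&\le\cQ\,\Big\|\Big(\sum_ia_i^21_{I_i}\Big)^{1/2}\Big\|_{L^p(\sigma)},\\
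  \Big\|\Big(\sum_i1_{I_i}\Big|\int_{I_i^c}\frac{f_i(y)\ud\sigma(y)}{|y-c_{I_i}|}\Big|^2\Big)^{1/2}\Big\|_{L^p(w)}&\le\cA_{\ell^2}\Big\|\Big(\sum_if_i^2\Big)^{1/2}\Big\|_{L^p(\sigma)},
\end{align*}
over all sequences of intervals $I_i$ (with centres $c_{I_i}$), numbers $a_i$ and functions $f_i$.

\begin{conjecture}[Hyt\"onen--Vuorinen]\label{conj}
Inequality \eqref{eq:norm} holds if and only if $\cQ+\cQ^*<\infty$. It also holds if and only if $\cA_{\ell^2}+\cA_{\ell^2}^*<\infty$ and the quadratic versions of the local testing conditions and of the weak boundedness property hold.
\end{conjecture}

All these conditions are necessary, since a bounded operator between $L^p$ spaces has a bounded $\ell^2$-valued extension; see \cite{HV}. We obtain their sufficiency, with scalar local testing and without weak boundedness.

\begin{corollary}\label{cor:HV}
Conjecture~\ref{conj} is true for all $1<p<\infty$ and all Radon measures. More precisely,
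\[
  \cN\eqsim\cQ+\cQ^*\eqsim\cH+\cH^*+\cA_{\ell^2}+\cA_{\ell^2}^*.
\]
\end{corollary}

\begin{proof}
For pairwise disjoint intervals $J$, consider the inequality
\begin{equation}\label{eq:D}
  \Big\|\Big(\sum_J\big(a_J\sigma(J)\kappa_J\big)^2\Big)^{1/2}\Big\|_{L^p(w)}\le C\Big(\sum_Ja_J^p\sigma(J)\Big)^{1/p}.
\end{equation}
It holds with $C=\cQ$, because $|H(1_J\ud\sigma)|\ge\sigma(J)\kappa_J$. It also holds with $C=\cA_{\ell^2}^*$: apply the adjoint of the starred inequality to the functions $a_J1_J$. Taking a single $J$ in \eqref{eq:D} gives $\cA\le C$. For $p>2$, H\"older's inequality on $I$ gives \eqref{eq:packDual} with $\cP\le C$. Since also $\cH\le\cQ$, the upper bounds for $\cN$ follow from Theorem~\ref{thm:main}.
\end{proof}

The proof uses neither the $L^2$ theorem nor its machinery of Haar expansions, random grids and energy. After a reduction to finitely many point masses, where all constants are finite and small terms can be absorbed, it has two main steps.

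In Section~\ref{sec:weak} we use the identity
\begin{equation}\label{eq:three}
  \frac1{(x-y)(x-z)}+\frac1{(y-x)(y-z)}+\frac1{(z-x)(z-y)}=0.
\end{equation}
It underlies Cotlar's formula for $(Hf)^2$ \cite{Cot}, and it is the collinear case of the curvature identity used by Melnikov and Verdera \cite{MV}. With it, the square of $H(f\ud\sigma)$ on an interval $I$ is estimated through $H(1_I\ud w)$. This upgrades testing on indicators to testing on bounded functions, and gives the weak type.

In Section~\ref{sec:strong} we pass from the two weak-type inequalities to the strong type by studying a pair of nonnegative extremal functions. Monotonicity of the kernel is essential there, as it is in \cite{LSSU}. In our setting it gives the nonlocal terms a favourable sign, so that they can be discarded. The one substantial result that we borrow is the theorem on positive dyadic operators with holes from \cite{Hyt}, recalled as Theorem~\ref{thm:dyadic}. We do not treat $L^p\to L^q$ bounds with $p\ne q$, or higher dimensions.

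\section{Set-up and preparations}

\subsection{Interpretation of the Hilbert transform}\label{ss:interp}

We adopt the framework of \cite{Hyt}. Call $[a,b)$ \emph{admissible} if $a,b$ are dyadic rationals; any translate of the dyadic system would do equally well. Let $\mathscr F$ be the linear span of the indicators of admissible intervals. A Hilbert transform is a bilinear form $B:\mathscr F\times\mathscr F\to\R$ such that
\[
  B(1_I,1_J)=\int_J\int_I\frac{\ud\sigma(y)\ud w(x)}{x-y}\qquad\text{for disjoint admissible }I,J.
\]
We abbreviate $\|f\|_p:=\|f\|_{L^p(\sigma)}$ and $\|g\|_{p'}:=\|g\|_{L^{p'}(w)}$. Then $\cN$, $\cW$, $\Hg$ and $\cH$ are the best constants, for $f,g\in\mathscr F$ and admissible $I$, in
\begin{gather*}
  |B(f,g)|\le\cN\|f\|_p\|g\|_{p'},\qquad |B(f,g)|\le\cW\|f\|_p\|g\|_\infty\, w(\{g\ne0\})^{1/p'},\\
  |B(1_I,g)|\le\Hg\,\sigma(I)^{1/p}\|g\|_{p'},\qquad |B(1_I,1_Ig)|\le\cH\,\sigma(I)^{1/p}\|g\|_{p'}.
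\end{gather*}
By duality, these define the functions $H(f\ud\sigma)$ in \eqref{eq:norm}, \eqref{eq:test} and \eqref{eq:weak} through $B(f,g)=\int H(f\ud\sigma)g\ud w$. In \eqref{eq:Ap} and \eqref{eq:pack}, Fatou's lemma shows that admissible and arbitrary intervals give the same constants.

\subsection{Necessity of the conditions}

\begin{lemma}\label{lem:nec}
We have $\cA\le\Hg\eqsim\cH+\cA$, as well as $\Hg^*\le\cW\le\cN$ and $\cP\lesssim\cW$. The same holds with starred and unstarred constants interchanged (and $\cN^*=\cN$).
\end{lemma}

\begin{proof}
The bounds $\cH\le\Hg$ and $\Hg^*\le\cW\le\cN$ are clear, and $\cA\le\Hg$ follows from $|H(1_I\ud\sigma)|\ge\sigma(I)\kappa_I$. Let $I=[a,b)$, and let $g\ge0$ be supported in $[b,\infty)$. For $y\in I$ and $x\ge b$ we have $1/(x-y)=\kappa_{[y,b)}(x)$. Hence
\[
  B(1_I,g)\le\cA\|g\|_{p'}\int_I\sigma[y,b)^{-1/p'}\ud\sigma(y)\le p\,\cA\,\|g\|_{p'}\,\sigma(I)^{1/p},
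\]
since $\sigma\{y\in I:\sigma[y,b)\le s\}\le s$ for all $s$. The left side of $I$ is similar, so $\Hg\lesssim\cH+\cA$.

If $p>2$, the weak type implies $\int_I|H(f\ud\sigma)|^2\ud w\lesssim\cW^2\|f\|_p^2\,w(I)^{1-2/p}$. Taking $f=\sum_J\pm a_J1_J$ and averaging over the signs gives \eqref{eq:packDual} with $\cP\lesssim\cW$.
\end{proof}

We record two simple consequences of $\cA^*<\infty$. Let $J,J'$ be disjoint intervals contained in an interval of length $r$. Then $\kappa_{J'}\ge1/r$ on $J$, so
\begin{equation}\label{eq:simple}
  \sigma(J)^{1/p'}w(J')^{1/p}\le\cA^*r.
\end{equation}
By H\"older's inequality it follows that, for $f\ge0$ and $\lambda>0$,
\begin{equation}\label{eq:simple2}
  \int_Jf\ud\sigma\ge\lambda r\quad\Longrightarrow\quad w(J')\le(\cA^*/\lambda)^p\int_Jf^p\ud\sigma.
\end{equation}

\begin{remark}
One may instead work with the truncations $H_\epsilon$, uniformly in $\epsilon$, as in \cite{LSSU,SW2}. The comparison in \cite[Section 2.4]{Hyt} carries over. Uniform testing and Muckenhoupt conditions produce a form $B$ as a Banach limit, with the same testing bounds. Conversely, let $B$ be bounded, and sum over the dyadic intervals $Q$ of a fixed length in $(\epsilon/4,\epsilon/2]$. The operator $H(f\ud\sigma)-\sum_Q1_QH(1_{3Q}f\ud\sigma)$ has norm $\lesssim\cN$, and it differs from $H_\epsilon$ by a single-scale operator that is bounded by \eqref{eq:simple}.
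\end{remark}

\subsection{Reduction to finitely many point masses}

Put
\[
  \cS:=\Hg^*+\cP\quad\text{if }p\ne2,\qquad\cS:=\Hg^*+\cA\quad\text{if }p=2.
\]
In view of Lemma~\ref{lem:nec}, Theorems~\ref{thm:main} and~\ref{thm:weak} follow from the two estimates
\begin{align}
  \cW&\lesssim\cS,\label{eq:goal1}\\
  \cN&\lesssim\cW+\cW^*,\label{eq:goal2}
\end{align}
together with the starred version of \eqref{eq:goal1}.

\begin{proposition}\label{prop:discrete}
It suffices to prove \eqref{eq:goal1} and \eqref{eq:goal2} for finitely supported $\sigma$ and $w$, with
\begin{equation}\label{eq:Bdiscrete}
  B(f,g)=\iint_{x\ne y}\frac{f(y)g(x)}{x-y}\ud\sigma(y)\ud w(x).
\end{equation}
\end{proposition}

\begin{proof}
Any two functions in $\mathscr F$ are linear combinations of the indicators of finitely many consecutive dyadic intervals $C_j=[j\ell,(j+1)\ell)$. Fix such a family. Let $\sigma_d:=\sum_j\sigma(C_j)\delta_{j\ell}$ and $w_d:=\sum_jw(C_j)\delta_{j\ell}$, and let $B_d$ be the form \eqref{eq:Bdiscrete} for these measures. We claim that all such linear combinations satisfy
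\begin{equation}\label{eq:discErr}
  |B(f,g)-B_d(f,g)|\lesssim\Hg^*\|f\|_p\|g\|_{p'}.
\end{equation}
If $|i-j|\le1$, then $B(1_{C_j},1_{C_i})$ and $B_d(1_{C_j},1_{C_i})$ are $O(\Hg^*\sigma(C_j)^{1/p}w(C_i)^{1/p'})$, by testing and by \eqref{eq:simple}, respectively. These terms are summed by H\"older's inequality. If $|i-j|\ge2$, the two kernels differ by $O(\ell/|x-y|^2)$ on $C_j\times C_i$. The pairs with $2^n\ell\le|x-y|<2^{n+1}\ell$, $n\ge0$, lie in products of distinct dyadic intervals of length $2^n\ell$ at distance $\lesssim 2^n\ell$. By \eqref{eq:simple}, they contribute $O(2^{-n}\cA^*\|f\|_p\|g\|_{p'})$. This proves \eqref{eq:discErr}.

Thus the constants $\Hg^*,\cW,\cW^*$ of the discrete pair exceed the original ones by at most $O(\Hg^*)$. Given an interval $J$, let $\tilde J$ be the union of those $C_j$ with $j\ell\in J$. It has the same measures as $J$ has in the discrete pair. If it is nonempty, then
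\begin{equation}\label{eq:kappaComp}
  \kappa_J(i\ell)\le2\kappa_{\tilde J}(x)\qquad\forall x\in C_i.
\end{equation}
So $\cA$ and $\cP$ increase at most by a constant factor. Hence \eqref{eq:goal1} and \eqref{eq:goal2} for the discrete pairs, together with \eqref{eq:discErr}, give the same estimates for $B$.
\end{proof}

\emph{From now on, $\sigma$ and $w$ are finitely supported, and $B$ is given by \eqref{eq:Bdiscrete}.} Common point masses are allowed. All constants are now finite, all functions and intervals may be used in their definitions, and $H\nu(x)=\int_{y\ne x}(x-y)^{-1}\ud\nu(y)$.

There are two symmetries. The reflection $x\mapsto-x$ changes the sign of $B$. The reflection combined with the interchange of $(\sigma,f,p)$ and $(w,g,p')$ preserves $B$; we call this the \emph{mirror symmetry}.

\subsection{Rising sun intervals}

We use a discrete form of F.~Riesz's construction.

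\begin{definition}
Let $g\ge0$ and $\tau>0$. A \emph{$g$-interval at level $\tau$} is an interval $G=[c,d]$, with $c<d$ in $\spt w$, such that
\[
  \int_{(x,d]}(g-\tau)\ud w>0\quad\text{for }c\le x<d,\qquad\int_{[c,d]}(g-\tau)\ud w\le0.
\]
We write $G^\circ:=(c,d]$ and
\[
  \psi_G:=(g-\tau)1_{G^\circ}-\theta1_{\{c\}},\qquad\theta:=\frac1{w\{c\}}\int_{G^\circ}(g-\tau)\ud w.
\]
The \emph{$f$-intervals} are defined by mirror symmetry.
\end{definition}

The definition gives
\begin{equation}\label{eq:sunFacts}
  0<\theta\le\tau-g(c),\qquad\int\psi_G\ud w=0,\qquad\tau w(G^\circ)+\theta w\{c\}=\int_{G^\circ}g\ud w.
\end{equation}
Suppose that $d\in\spt w$, $g(d)>\tau$, and $\int_{[a,d]}(g-\tau)\ud w\le0$ for some $a<d$. Then $d$ is the right end-point of a $g$-interval contained in $[a,d]$: let $c$ be the largest such $a$ in $\spt w$.

\begin{lemma}\label{lem:sign}
If $f\ge0$ and $G$ is a $g$-interval, then $B(f,\psi_G)\le B(1_Gf,\psi_G)$.
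\end{lemma}

\begin{proof}
For $y\notin G$, the vanishing integral of $\psi_G$ gives
\[
  \int\frac{\psi_G(x)}{x-y}\ud w(x)=-\int_c^d\Big(\int_{(t,d]}\psi_G\ud w\Big)\frac{\ud t}{(t-y)^2}\le0.\qedhere
\]
\end{proof}

\section{Positive kernel theory}

\subsection{The Hardy operator}

The following is a form of Muckenhoupt's theorem \cite{Muc}, with a standard proof.

\begin{lemma}\label{lem:Hardy}
For every $t\in\R$ and $f,g\ge0$,
\[
  \iint_{x\ne y}\frac{f(y)g(x)}{|x-t|+|y-t|}\ud\sigma(y)\ud w(x)\lesssim(\cA+\cA^*)\|f\|_p\|g\|_{p'}.
\]
In particular, $B$ satisfies this bound for functions supported on complementary half-lines.
\end{lemma}

\begin{proof}
By continuity in $t$, we may assume that distinct atoms have distinct distances to $t$. By symmetry, it suffices to treat $|y-t|<|x-t|$. Let $\Phi(r):=\int_{|y-t|<r}f\ud\sigma$ and $r_k:=\sup\{r:\Phi(r)\le2^k\}$ for $k\in\Z$. If $r_k<r\le r_{k+1}$, then
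\[
  \Phi(r)\le2^{k+1}\le4\int_{A_k}f\ud\sigma,\qquad A_k:=\{y:r_{k-1}\le|y-t|\le r_k\}.
\]
Outside $J_k:=[t-r_k,t+r_k]$ we have $1/|x-t|\le2\kappa_{J_k}(x)$. Therefore
\[
  \int\frac{\Phi(|x-t|)^p}{|x-t|^p}\ud w(x)\lesssim\sum_{k:\,r_k<r_{k+1}}\|1_{A_k}f\|_p^p\,\sigma(J_k)^{p-1}\|\kappa_{J_k}\|_{L^p(w)}^p\le2\cA^p\|f\|_p^p,
\]
since each point lies in at most two of the sets $A_k$ that occur. H\"older's inequality completes the proof.
\end{proof}

\subsection{The maximal function with a hole}

Let $I(x,r):=[x-r,x+r]$ and
\[
  M\nu(x):=\sup_{r>0}\frac{\nu(I(x,r)\setminus\{x\})}r.
\]
Summing over dyadic annuli gives
\begin{equation}\label{eq:tail}
  \int_{|y-x|\ge r}\frac{\ud\nu(y)}{(x-y)^2}\lesssim\frac{M\nu(x)}r.
\end{equation}

\begin{lemma}\label{lem:M}
If $\ud\nu=f\ud\sigma$ with $f\ge0$, then $w\{M\nu>\lambda\}\lesssim(\cA^*\|f\|_p/\lambda)^p$.
\end{lemma}

\begin{proof}
By reflection, it suffices to estimate the set $\Omega$ of those $x\in\spt w$ for which $\nu(x,b]>\lambda(b-x)$ for some $b>x$. Let $a:=\min\Omega$, and let $b>a$ maximize $\nu(a,b]-\lambda(b-a)$. Then $b\notin\Omega$, and $\nu(x,b]\ge\lambda(b-x)$ for $a\le x\le b$.

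Choose $z\in(a,b]$ so that both $(a,z]$ and $[z,b]$ carry at least half of $\nu(a,b]$. Apply \eqref{eq:simple2}, with $\lambda/2$ in place of $\lambda$, to the pairs
\[
  (J,J')=\big([z,b],[a,z)\big),\qquad\big((a,z],(z,b)\big),\qquad\big((z,b],\{z\}\big).
\]
Here $r=b-a$ for the first two pairs, and $r=b-z$ for the last, which is needed only if $z<b$. We obtain $w[a,b)\lesssim(\cA^*/\lambda)^p\int_{(a,b]}f^p\ud\sigma$. Now repeat the argument to the right of $b$, and add up.
\end{proof}

\subsection{Lacunary partitions}

We need the following case of the theorem in \cite[Section 6.1]{Hyt}, which descends from Sawyer's work on positive operators \cite{Saw}.

\begin{theorem}[Hyt\"onen]\label{thm:dyadic}
Let $1<p<\infty$, let $\mathscr D$ be a dyadic system on $\R$, let $\lambda_Q\ge0$, and put
\[
  \Gamma(f,g):=\sum_{Q\in\mathscr D}\lambda_Q\int_{Q_{\operatorname{left}}}f\ud\sigma\int_{Q_{\operatorname{right}}}g\ud w,
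\]
where $Q_{\operatorname{left}},Q_{\operatorname{right}}$ are the halves of $Q$. Suppose that, for all $Q\in\mathscr D$ and $f,g\ge0$,
\begin{gather*}
  \lambda_Q\,\sigma(Q_{\operatorname{left}})^{1/p'}w(Q_{\operatorname{right}})^{1/p}\le C,\\
  \Gamma(1_Q,g)\le C\sigma(Q)^{1/p}\|g\|_{p'},\qquad\Gamma(f,1_Q)\le C\|f\|_p\,w(Q)^{1/p'}.
\end{gather*}
Then $|\Gamma(f,g)|\lesssim C\|f\|_p\|g\|_{p'}$ for all $f,g$.
\end{theorem}

Write $\cC:=\cW+\cW^*$. By Lemma~\ref{lem:nec}, $\cC$ dominates $\Hg,\Hg^*,\cA$ and $\cA^*$.

\begin{proposition}\label{prop:lac}
Let $-\infty=t_0<t_1<\dots<t_n=\infty$ and $R_k:=\R\cap(t_{k-1},t_k]$. Suppose that $w(R_{k+1})\ge2w(R_k)$ for $1\le k\le n-2$. Then
\[
  \sum_{k\ne l}|B(1_{R_l}f,1_{R_k}g)|\lesssim\cC\|f\|_p\|g\|_{p'}.
\]
\end{proposition}

\begin{proof}
We may assume $f,g\ge0$. Write $B=B^0+B^+-B^-$, where the three forms collect the terms with $l=k$, $l<k$ and $l>k$. Both $B^+$ and $B^-$ have nonnegative kernels.

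\emph{The form $B^-$.} The function $U_l(x):=\int_{R_l}f(y)(y-x)^{-1}\ud\sigma(y)$ is nondecreasing to the left of $R_l$. For $k<l$, lacunarity and Lemma~\ref{lem:Hardy} give
\[
  \|1_{R_k}U_l\|_{L^p(w)}\le2^{(k+1-l)/p}\|1_{R_{l-1}}U_l\|_{L^p(w)}\lesssim2^{(k-l)/p}\,\cC\|1_{R_l}f\|_p.
\]
Summing the geometric series shows that $B^-$ has norm $\lesssim\cC$.

\emph{Testing conditions for $B^+$.} For an interval $J$, apply testing on each $J\cap R_k$ and then H\"older's inequality. This gives $|B^0(1_J,g)|\le\cC\sigma(J)^{1/p}\|g\|_{p'}$, and likewise the dual bound. Since $B^+=B-B^0+B^-$, we conclude that
\begin{equation}\label{eq:Bplus}
  B^+(1_J,g)\lesssim\cC\,\sigma(J)^{1/p}\|g\|_{p'},\qquad B^+(f,1_J)\lesssim\cC\|f\|_p\,w(J)^{1/p'}.
\end{equation}

\emph{Dyadic models for $B^+$.} Consider the three dyadic systems
\[
  \mathscr D^u:=\{2^{-m}([0,1)+j+(-1)^mu/3):m,j\in\Z\},\qquad u=0,1,2.
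\]
Let $\Gamma^u$ be the form of Theorem~\ref{thm:dyadic} for $\mathscr D^u$, with $\lambda_Q:=1/|Q|$ if $Q$ contains some $t_k$, and $\lambda_Q:=0$ otherwise. Given $y<x$, one of the systems has an interval $Q\supseteq[y,x]$ with $|Q|\le6(x-y)$. The smallest such $Q$ has $y$ in its left half and $x$ in its right half. Hence $B^+\le6\sum_u\Gamma^u$.

Conversely, within one system, a pair $(y,x)$ lies in at most one product $Q_{\operatorname{left}}\times Q_{\operatorname{right}}$. If $y$ and $x$ belong to different blocks $R_k$, then $\lambda_Q\le1/(x-y)$, the kernel of $B^+$. If both belong to $R_k$ and $\lambda_Q\ne0$, then $Q$ contains a point $t\in\{t_{k-1},t_k\}$, and $\lambda_Q\le2/(|x-t|+|y-t|)$. By Lemma~\ref{lem:Hardy} on each block,
\[
  \Gamma^u(f,g)\le B^+(f,g)+O(\cC\|f\|_p\|g\|_{p'}).
\]
With \eqref{eq:Bplus} and \eqref{eq:simple}, this verifies the hypotheses of Theorem~\ref{thm:dyadic} with $C\lesssim\cC$. So each $\Gamma^u$, and hence $B^+$, has norm $\lesssim\cC$.
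\end{proof}

\section{The local estimate and the weak type}\label{sec:weak}

In this section we prove \eqref{eq:goal1}. Throughout, $f\ge0$, $\ud\nu:=f\ud\sigma$ and $h:=H\nu$. Recall that $\cA^*\le\Hg^*\le\min(\cS,\cW)$.

\subsection{Maximal truncations}

Let
\[
  H_r\nu(x):=\int_{|y-x|>r}\frac{\ud\nu(y)}{x-y},\qquad H_\#\nu:=\sup_{r>0}|H_r\nu|.
\]
The next proof is a two-weight version of the non-homogeneous Cotlar inequality of \cite{NTV}.

\begin{lemma}\label{lem:Cotlar}
We have $w\{H_\#\nu>\lambda\}\lesssim(\cW\|f\|_p/\lambda)^p$.
\end{lemma}

\begin{proof}
For $x\in\spt w$, put
\[
  M_1(x):=\sup_{r>0}\frac{\int_{I(x,r)}|h|\ud w}{w(I(x,r))},\qquad
  M_2(x):=\sup_{r>0}\Big(\frac{\int_{I(x,r)}f^p\ud\sigma}{w(I(x,r))}\Big)^{1/p}.
\]
By the Besicovitch covering lemma and \eqref{eq:weak}, both $M_1$ and $\cW M_2$ satisfy the asserted weak-type bound. So does $M\nu$, by Lemma~\ref{lem:M}. It therefore suffices to show that
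\[
  |H_r\nu(x)|\lesssim M_1(x)+\cW M_2(x)+M\nu(x).
\]
Let $I_k:=I(x,2^kr)$, and let $n\ge0$ be minimal with $w(I_{n+1})\le4^pw(I_n)$. For $k<n$ we have $w(I_k)\lesssim4^{p(k-n)}w(I_n\setminus I_k)$. By \eqref{eq:simple},
\[
  \nu(I_k)\le M_2(x)\,w(I_k)^{1/p}\sigma(I_k)^{1/p'}\lesssim M_2(x)\,4^{k-n}\cA^*2^nr=2^{k-n}\cA^*M_2(x)\cdot2^kr.
\]
Estimating the last two annuli by $M\nu(x)$, we get
\[
  \int_{I_{n+1}\setminus I_0}\frac{\ud\nu(y)}{|x-y|}\lesssim\cW M_2(x)+M\nu(x).
\]
The function $H(1_{I_{n+1}^c}\nu)=h-H(1_{I_{n+1}}\nu)$ oscillates by $O(M\nu(x))$ on $I_n$, by \eqref{eq:tail}. By \eqref{eq:weak}, its $w$-average over $I_n$ is at most
\[
  M_1(x)+\cW\|1_{I_{n+1}}f\|_p\,w(I_n)^{-1/p}\le M_1(x)+4\cW M_2(x)
\]
in absolute value. This bounds its value at $x$, and completes the proof.
\end{proof}

\subsection{The three-point identity}

Let $\cL$ be the best constant in
\begin{equation}\label{eq:L}
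  \int_I|H(f\ud\sigma)|\ud w\le\cL\|f\|_p\,w(I)^{1/p'}
\end{equation}
over all $f\ge0$ and all intervals $I$. The following is the key estimate of the paper.

\begin{proposition}\label{prop:local}
For every $\Lambda>\cS$,
\[
  \cL\lesssim(\Lambda\cS)^{1/2}+\Lambda^{1-p}\cW^p.
\]
\end{proposition}

\begin{proof}
If $f$ is supported outside $I$ and on one side of it, then $h$ has constant sign on $I$, and \eqref{eq:L} holds with the constant $\Hg^*$. So let $f$ be supported in $I$. Multiplying $w$ by a constant $c$ multiplies $\cL,\cS,\cW$ by $c^{1/p}$, and we may scale $\Lambda$ in the same way. Hence we may assume that $w(I)=\|f\|_p=1$. Let
\[
  \Omega:=\{x\in I\cap\spt w:\ M\nu(x)\le\Lambda,\ H_\#\nu(x)\le\Lambda\}.
\]
By Lemmas~\ref{lem:M} and~\ref{lem:Cotlar}, $w(I\setminus\Omega)\lesssim(\cW/\Lambda)^p$. So \eqref{eq:weak} gives
\[
  \int_{I\setminus\Omega}|h|\ud w\lesssim\Lambda^{1-p}\cW^p.
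\]
It remains to show that $\int_\Omega|h|\ud w\lesssim(\Lambda\cS)^{1/2}$. Condition \eqref{eq:Ap}, starred and applied to a single point, gives
\begin{equation}\label{eq:atom}
  w\{x\}^{1/p}\,|H(\phi\ud\sigma)(x)|\le\cA^*\|\phi\|_p\qquad\text{for all }x\text{ and }\phi.
\end{equation}
This settles the case $\#\Omega\le1$, and we assume $\#\Omega\ge2$.

\emph{Step 1: a partition.} Let $\mathscr J$ consist of the maximal dyadic intervals $J$ such that $9J$ contains at most one point of $\Omega$. They form a locally finite partition of $\R$. If $J'$ were adjacent to $J$ with $|J'|\le|J|/4$, then the ninefold dilate of the parent of $J'$ would lie in $9J$, contradicting maximality. So adjacent intervals have lengths within a factor of $2$. Hence the union $J^*$ of $J$ and its two neighbours satisfies $2J\subseteq J^*\subseteq5J$.

Write $x\sim y$ if $x$ and $y$ lie in equal or adjacent intervals of $\mathscr J$. Let $\omega:=1_Iw$, and put
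\[
  \tilde h(y):=\int_{z\not\sim y}\frac{\ud\nu(z)}{y-z},\qquad u(y):=\int_{x\not\sim y}\frac{\ud\omega(x)}{y-x}.
\]

By maximality, $19J$ contains two distinct points $x_1,x_2\in\Omega$. The two punctured intervals $I(x_i,40|J|)\setminus\{x_i\}$ together cover $60J$. Therefore
\begin{equation}\label{eq:growth}
  \nu(60J)\lesssim\Lambda|J|.
\end{equation}
With $r:=20|J|$ we have $J^*\subseteq I(x_1,r)\subseteq60J$, and $|y-x_1|\le r/2$ for $y\in J$. By \eqref{eq:growth} and \eqref{eq:tail}, $|\tilde h(y)-H_r\nu(x_1)|\lesssim\Lambda$ for $y\in J$. On $J$ we also have $u=H(1_I\ud w)-H(1_{I\cap J^*}\ud w)$, and the intervals $J^*$ have overlap $3$. Consequently
\begin{equation}\label{eq:hu}
  \sup_{\R}|\tilde h|\lesssim\Lambda,\qquad\|u\|_{L^{p'}(\sigma)}\lesssim\Hg^*.
\end{equation}
Finally, $h-\tilde h=H(1_{J^*}\nu)$ on $J$, and $J$ contains at most one point of $\Omega$. So \eqref{eq:atom} gives
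\[
  \int_\Omega|h-\tilde h|^p\ud w\le(\cA^*)^p\sum_{J}\|1_{J^*}f\|_p^p\le3\cS^p.
\]
Since $w(I)=1$, it now suffices to prove that
\begin{equation}\label{eq:square}
  \int\tilde h^2\ud\omega\lesssim\Lambda\cS.
\end{equation}

\emph{Step 2: symmetrization.} Integrate \eqref{eq:three} with respect to $\ud\omega(x)\ud\nu(y)\ud\nu(z)$ over the triples with $x\not\sim y$, $x\not\sim z$ and $y\not\sim z$. The last two terms give equal contributions. The result is
\[
  \Big(\int\tilde h^2\ud\omega-T_1\Big)+2\Big(\int\tilde h\,u\ud\nu-T_2\Big)=0,
\]
where
\begin{align*}
  T_1&:=\iiint_{y\sim z,\ x\not\sim y,\ x\not\sim z}\frac{\ud\omega(x)\ud\nu(y)\ud\nu(z)}{(x-y)(x-z)},\\
  T_2&:=\iiint_{x\sim z,\ y\not\sim x,\ y\not\sim z}\frac{\ud\omega(x)\ud\nu(y)\ud\nu(z)}{(y-x)(y-z)}.
\end{align*}
By \eqref{eq:hu} and H\"older's inequality, $|\int\tilde h\,u\,f\ud\sigma|\lesssim\Lambda\cS$.

\emph{Step 3: the term $T_2$.} If $x\in J$, the conditions in $T_2$ give $z\in J^*$, $|x-z|\le3|J|$, $|y-x|\ge|J|/2$ and $|y-z|\ge|J|/4$. In particular, $|y-x|\lesssim|y-z|$. By \eqref{eq:growth}, \eqref{eq:tail} and Lemma~\ref{lem:M},
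\[
  |T_2|\lesssim\sum_J\nu(J^*)\int_J\int_{|y-x|\ge|J|/2}\frac{\ud\nu(y)}{(x-y)^2}\ud\omega(x)
  \lesssim\Lambda\int_IM\nu\ud w\lesssim\Lambda\cA^*.
\]

\emph{Step 4: the term $T_1$.} Put
\[
  D_J(x):=\frac{\nu(J)\,1_{(2J)^c}(x)}{|x-c_J|},\qquad D:=\Big(\sum_JD_J^2\Big)^{1/2}.
\]
Then $|T_1|\lesssim\int\sum_{J,J'}D_JD_{J'}\ud\omega\lesssim\int D^2\ud\omega$, where the sum is over equal or adjacent $J,J'$.

Let $a_J$ be the $\sigma$-average of $f$ over $J\cap I$. Then
\[
  D_J\lesssim a_J\,\sigma(J\cap I)\,\kappa_{J\cap I},\qquad\sum_Ja_J^p\,\sigma(J\cap I)\le1.
\]
For $p>2$, \eqref{eq:packDual} gives $\int D^2\ud\omega\lesssim\cP^2$. For $p=2$, \eqref{eq:Ap} gives $\int D^2\ud\omega\lesssim\cA^2$.

Let $p<2$. The set $\{D_J>\lambda\}$, if nonempty, consists of two intervals that are disjoint from $J$. They lie, together with $J$, in an interval of length $2\nu(J)/\lambda$. By \eqref{eq:simple2}, $w\{D_J>\lambda\}\lesssim(\cA^*/\lambda)^p\|1_Jf\|_p^p$. Also $D_J\lesssim\Lambda$ by \eqref{eq:growth}. Hence
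\[
  \int D^2\ud\omega\lesssim\Lambda^{2-p}(\cA^*)^p\sum_J\|1_Jf\|_p^p\le\Lambda^{2-p}\cS^p.
\]
Since $\cS<\Lambda$, we have $|T_1|\lesssim\Lambda\cS$ in all three cases. This proves \eqref{eq:square}.
\end{proof}

\subsection{From intervals to arbitrary sets}

A statement like the next one, for maximal truncations, is due to Lacey, Sawyer and Uriarte-Tuero \cite{LSU}.

\begin{lemma}\label{lem:WL}
We have $\cW\lesssim\cL$.
\end{lemma}

\begin{proof}
Splitting according to signs, and reflecting if necessary, we need only bound $B(f,1_E)$ from above, for $f\ge0$ with $\|f\|_p=1$ and $E\subseteq\spt w$. Let $g:=1_E$ and $0<\tau<1$.

Starting from the rightmost point of $E$ and moving left, select disjoint $g$-intervals $G$ at level $\tau$, each ending at the rightmost point of $E$ not yet covered. Either this exhausts $E$, in which case we put $E_0:=\varnothing$, or it stops at some $d\in E$ with $\int_{(-\infty,d]}(g-\tau)\ud w>0$, and we put $E_0:=E\cap(-\infty,d]$. In both cases $E_0$ lies in an interval of $w$-measure at most $w(E)/\tau$. We have
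\[
  1_E=1_{E_0}+\sum_G\psi_G+\gamma,\qquad\gamma:=\sum_G1_G(g-\psi_G).
\]
By \eqref{eq:sunFacts}, $0\le\gamma\le\tau$ and $\int\gamma\ud w\le w(E)$. Therefore
\[
  B(f,\gamma)\le\cW\int_0^\tau w\{\gamma>s\}^{1/p'}\ud s\le\cW\,\tau^{1/p}w(E)^{1/p'}.
\]
Next, $B(f,1_{E_0})\le\cL(w(E)/\tau)^{1/p'}$. Since $|\psi_G|\le1_{G^\circ}+\theta1_{\{c\}}$, Lemma~\ref{lem:sign} and \eqref{eq:sunFacts} give
\[
  B(f,\psi_G)\le\cL\|1_Gf\|_p\big(w(G^\circ)^{1/p'}+\theta\,w\{c\}^{1/p'}\big)\le2\cL\|1_Gf\|_p\Big(\frac{w(E\cap G)}\tau\Big)^{1/p'}.
\]
Summing over $G$ by H\"older's inequality, we arrive at $\cW\lesssim\tau^{1/p}\cW+\tau^{-1/p'}\cL$. For small $\tau$, the first term is absorbed.
\end{proof}

\begin{proof}[Proof of \eqref{eq:goal1}]
We may assume that $\cW>\cS$. Proposition~\ref{prop:local} with $\Lambda=K\cW$, $K\ge1$, and Lemma~\ref{lem:WL} give
\[
  \cW\lesssim(K\cW\cS)^{1/2}+K^{1-p}\cW.
\]
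For $K$ large, depending only on $p$, this yields $\cW\lesssim\cS$.
\end{proof}

\begin{remark}\label{rem:two}
For $p=2$, the finiteness of $\cA$ is not necessary for the weak type: take $\sigma=\delta_0$ and $\ud w=|x|1_{[-1,1]}\ud x$. Let $\cA_{\operatorname{weak}}$ be the best constant in \eqref{eq:D} with $L^{2,\infty}(w)$ on the left. Then, for arbitrary Radon measures,
\[
  \cW\eqsim\Hg^*+\cA_{\operatorname{weak}}\qquad(p=2).
\]
For necessity, note that at each point the random sum $|\sum_J\pm a_JH(1_J\ud\sigma)|$ is at least half of the corresponding square function, with probability bounded below.

For sufficiency, redefine $\cS:=\Hg^*+\cA_{\operatorname{weak}}$. Proposition~\ref{prop:discrete} still applies, by \eqref{eq:kappaComp}. Assume $\cS<\cW$, and put $\mu:=(\cS\cW)^{1/2}$ and $\Lambda:=K\cW$. In the proof of Proposition~\ref{prop:local}, the set $I_0:=I\cap\{D>\mu\}$ has $w(I_0)\lesssim\cS/\cW$, so $\int_{I_0}|h|\ud w\lesssim\mu$. Run that proof with $\omega:=1_{I\setminus I_0}w$. By the dual form of \eqref{eq:weak}, this changes $u$ by $O(\cW w(I_0)^{1/2})=O(\mu)$ in $L^2(\sigma)$. The bound for $T_2$ is unaffected, and $|T_1|\lesssim\mu^2$. Thus $\cL\lesssim(K\cW\mu)^{1/2}+K^{-1}\cW$, and Lemma~\ref{lem:WL} again gives $\cW\lesssim\cS$.
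\end{remark}

\section{Extremal functions and the strong type}\label{sec:strong}

It remains to prove \eqref{eq:goal2}, that is, $\cN\lesssim\cC$.

\subsection{Functions with a monotone majorant}

\begin{proposition}\label{prop:mono}
Let $\beta\ge0$ be nonincreasing on an interval $I$ and zero outside it. If $|g|\le\beta$, then for all $f$,
\[
  |B(f,g)|\lesssim\cC\|f\|_p\|\beta\|_{p'}.
\]
\end{proposition}

\begin{proof}
The part of $f$ outside $I$ is handled by Lemma~\ref{lem:Hardy}. So we may restrict both measures to $I$, which does not increase $\cC$, and assume $w\ne0$.

We choose the blocks $R_k=(t_{k-1},t_k]$ of Proposition~\ref{prop:lac} as follows. Let $t_1$ be the first atom of $w$. Let $t_{k+1}$ be the first point with $w(t_k,t_{k+1}]\ge2w(R_k)$; when there is none, put $t_{k+1}:=\infty$ and stop. The terms $B(1_{R_l}f,1_{R_k}g)$ with $k\ne l$ are controlled by Proposition~\ref{prop:lac}.

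By construction, $w(R_k\setminus\{t_k\})\le2w(R_{k-1})$, where $R_0:=\varnothing$. Also, the values of $\beta$ on $R_k\cap I$ do not exceed those on $R_{k-1}\cap I$. Applying \eqref{eq:weak} separately to $R_k\setminus\{t_k\}$ and to $\{t_k\}$, we obtain
\[
  |B(1_{R_k}f,1_{R_k}g)|\le\cW\|1_{R_k}f\|_p\big(2\|1_{R_{k-1}}\beta\|_{p'}+\|1_{R_k}\beta\|_{p'}\big).
\]
H\"older's inequality sums these terms.
\end{proof}

\subsection{Heavy intervals}

Fix $f,g\ge0$ and a parameter $0<\epsilon<1$. In the rest of the paper, implicit constants are independent of $\epsilon$. A $g$-interval $G$ at level $\tau$ is called \emph{heavy} if
\begin{equation}\label{eq:heavy}
  \int_{G^\circ}g^{p'}\ud w>2^{p'}\tau^{p'-1}\int_{G^\circ}g\ud w+\epsilon\int_Gf^p\ud\sigma.
\end{equation}
Heavy $f$-intervals are defined by mirror symmetry.

In the absence of heavy intervals, $g$ has a monotone majorant up to a small error. The averaging over levels below is modelled on the proof of Gehring's lemma \cite{Geh}.

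\begin{lemma}\label{lem:light}
Suppose that the interval $I$ contains no heavy $g$-interval, and put $X:=\int_If^p\ud\sigma$ and $Y:=\int_Ig^{p'}\ud w$. Then, for every integer $m\ge1$ and every function $\phi$,
\[
  |B(\phi,1_Ig)|\lesssim\Big(2^m\cC\,Y^{1/p'}+\cN\Big(\frac Ym+\epsilon X\Big)^{1/p'}\Big)\|\phi\|_p,
\]
with an implicit constant independent of $m$.
\end{lemma}

\begin{proof}
For $x\in I$, let $A(x)$ be the $w$-average of $g$ over $I\cap(-\infty,x]$, understood as zero if this set is null. Put
\[
  \beta(x):=\sup\{A(x'):x'\in I,\ x'\ge x\}.
\]
Then $\beta$ is nonincreasing on $I$, and $\|1_I\beta\|_{p'}\le pY^{1/p'}$ by Doob's inequality. Proposition~\ref{prop:mono} takes care of the part of $1_Ig$ where $g\le2^m\beta$. So it suffices to prove that
\begin{equation}\label{eq:large}
  \int_{I\cap\{g>2^m\beta\}}g^{p'}\ud w\lesssim\frac Ym+\epsilon X.
\end{equation}

For $\tau\in2^\Z$, let
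\[
  \Omega_\tau:=\{x\in I\cap\spt w:\ g(x)>\tau,\ \ \beta(x)\le\tau<2^m\beta(x)\}.
\]
Every $d\in\Omega_\tau$ has $A(d)\le\tau<g(d)$. It is therefore the right end-point of a $g$-interval $G=[c,d]\subseteq I$ at level $\tau$, and $c\notin\Omega_\tau$ because $g(c)<\tau$. Proceeding from right to left, we obtain a disjoint family $\mathscr G_\tau$ of such intervals, whose parts $G^\circ$ cover $\Omega_\tau$.

If $c\le x<d$, the average of $g$ over $(x,d]$ exceeds $\tau\ge A(d)$, so $A(x)\le A(d)$. Hence $\beta$ is constant on $G$, and $\beta\le\tau<2^m\beta$ throughout $G$. It follows that each point of $I$ is covered by $\mathscr G_\tau$ for at most $m$ values of $\tau$. On the other hand, each point of $I\cap\spt w$ with $g>2^m\beta$ has $\beta>0$, and lies in $m$ of the sets $\Omega_\tau$.

Since $\tau w(G^\circ)<\int_{G^\circ}g\ud w$, we have $\int_{G^\circ}g\ud w\le2\int_{G^\circ\cap\{g>\tau/2\}}g\ud w$. As none of the intervals is heavy,
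\begin{align*}
  m\int_{I\cap\{g>2^m\beta\}}g^{p'}\ud w&\le\sum_\tau\sum_{G\in\mathscr G_\tau}\int_{G^\circ}g^{p'}\ud w\\
  &\le2^{p'+1}\sum_\tau\tau^{p'-1}\int_{I\cap\{g>\tau/2\}}g\ud w+\epsilon mX\lesssim Y+\epsilon mX.
\end{align*}
This is \eqref{eq:large}.
\end{proof}

\subsection{Completion of the proof}

Let $\cN_\pm$ be the maximum of $\pm B(f,g)$ over $f,g\ge0$ with $\|f\|_p=\|g\|_{p'}=1$. Then $\cN\le4\max(\cN_+,\cN_-)$. After a reflection, we may assume that $0<\cN\le4\cN_+$.

Fix a pair $f,g$ attaining $\cN_+$. The case of equality in H\"older's inequality shows that
\begin{equation}\label{eq:EL}
  \max\{H(f\ud\sigma),0\}=\cN_+\,g^{p'-1}\qquad\text{on }\spt w,
\end{equation}
and the mirror image of this equation holds as well. Define heavy intervals with respect to this pair, and let $m:=\lceil\epsilon^{-2}\rceil$.

\emph{Case 1: there are no heavy intervals.} Apply Lemma~\ref{lem:light} with $\phi=f$ and an interval $I$ containing both supports. This gives
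\begin{equation}\label{eq:case1}
  \cN\lesssim B(f,g)\lesssim2^m\cC+\epsilon^{1/p'}\cN.
\end{equation}

\emph{Case 2: there is a heavy interval.} All end-points lie in a finite set, so there is a shortest heavy interval among those of both kinds. By mirror symmetry, we may assume that it is a $g$-interval $G=[c,d]$, at level $\tau$. Write $\psi:=\psi_G$ and $Y:=\int_{G^\circ}g^{p'}\ud w>0$.

We first bound $B(f,\psi)$ from below. By \eqref{eq:EL}, $H(f\ud\sigma)\le\cN_+g^{p'-1}$ on $\spt w$, with equality where $g>0$. Where $g=0$, we have $\psi\le0$. Using also $g(c)<\tau$ and $\int_{G^\circ}(g-\tau)\ud w>0$, we find that
\begin{align*}
  B(f,\psi)\ge\cN_+\int\psi\,g^{p'-1}\ud w
  &=\cN_+\int_{G^\circ}(g-\tau)\big(g^{p'-1}-g(c)^{p'-1}\big)\ud w\\
  &\ge\cN_+\int_{G^\circ}(g-\tau)\big(g^{p'-1}-\tau^{p'-1}\big)\ud w.
\end{align*}
The last integrand is nonnegative, and it is $\gtrsim g^{p'}$ where $g\ge2\tau$. By \eqref{eq:heavy},
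\[
  \int_{G^\circ\cap\{g<2\tau\}}g^{p'}\ud w\le(2\tau)^{p'-1}\int_{G^\circ}g\ud w\le\frac Y2.
\]
Therefore
\begin{equation}\label{eq:lower}
  B(f,\psi)\gtrsim\cN Y.
\end{equation}

For the upper bound, \eqref{eq:sunFacts} and \eqref{eq:heavy} give
\[
  \|\psi\|_{p'}^{p'}\le Y+\tau^{p'-1}\big(\tau w(G^\circ)+\theta w\{c\}\big)\le2Y,\qquad\int_Gf^p\ud\sigma\le\frac Y\epsilon.
\]
By Lemma~\ref{lem:sign},
\[
  B(f,\psi)\le B(1_{\{c\}}f,\psi)+B(1_{G^\circ}f,\psi).
\]
The first term is $\lesssim\cC\epsilon^{-1/p}Y$, by testing on the point $c$. Every $f$-interval contained in $G^\circ$ is shorter than $G$, so none of them is heavy. The mirror image of Lemma~\ref{lem:light} therefore applies to the second term, with $I=G^\circ$:
\[
  |B(1_{G^\circ}f,\psi)|\lesssim\Big(2^m\cC\Big(\frac Y\epsilon\Big)^{1/p}+\cN\Big(\frac Y{m\epsilon}+\epsilon Y\Big)^{1/p}\Big)Y^{1/p'}.
\]
Comparing with \eqref{eq:lower} and dividing by $Y$, we obtain
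\begin{equation}\label{eq:case2}
  \cN\lesssim2^m\epsilon^{-1/p}\,\cC+\epsilon^{1/p}\cN.
\end{equation}

Now choose $\epsilon$, depending only on $p$, so small that the last term can be absorbed in \eqref{eq:case1}, in \eqref{eq:case2} and in the mirror image of \eqref{eq:case2}. Since $\cN$ is finite, we get $\cN\lesssim\cC$ in every case. This is \eqref{eq:goal2}, and Theorems~\ref{thm:main} and~\ref{thm:weak} are proved.

\end{document}
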